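# Exact Lagrangians in plumbings and the roots of a quiver

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the plumbing of copies of $T^*S^2$ along an arbitrary finite graph. We prove that a class in $H_2(X)$ is represented by a closed connected embedded exact Lagrangian if and only if it is an indivisible root of the graph. Every such Lagrangian is orientable and has Maslov class zero. For a framed plumbing without loops, the classes of exact fillings of the framing are the weights of the corresponding integrable highest weight module. Thus a filling exists precisely when the Nakajima quiver variety is nonempty.

The Lagrangians are obtained by minimizing an energy on holomorphic curves near a multiple of the core. The converse uses Floer theory and a point count for multiplicative quiver varieties.

## 1. Introduction

The ADHM construction [ADHM78] describes instantons by linear data on a quiver. Nakajima [Nak94, Nak98] extended these data to arbitrary graphs and showed that their moduli spaces realize the integrable representations of Kac–Moody algebras. Behind this lies Kac's theorem [Kac80]: the dimension vectors of indecomposable representations of a quiver are its positive roots.

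Hu, Lau and Tan [HLT24] placed these varieties in the symplectic geometry of a four-manifold. Given a graph $\Gamma$, let $X$ be the plumbing of copies of $T^*S^2$ along $\Gamma$. They obtain Nakajima quiver varieties as formal deformation spaces of the immersed core of $X$, equipped with bundles of arbitrary ranks. In affine type $A$, they identify stable deformations of the core with fibers of a Lagrangian torus fibration.

For a general graph, this leaves a basic question: *which of these formal branes have the class of an embedded Lagrangian?* Dehn twists produce spheres in all real roots. An imaginary root, however, may cover the components of the core with arbitrary multiplicities, and surgery on the double points of the core does not reach it. Our main result answers the question for exact Lagrangians. Loops and multiple edges are allowed.

**Theorem 1.1** (Theorems 3.7, 4.1 and 4.6). *Let $X$ be the plumbing along a finite graph $\Gamma$.*

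1. *Every indivisible root $d$ of $\Gamma$ is the class of a closed connected embedded exact Lagrangian, of genus $1+\frac12d^2$.*
2. *Every closed connected embedded exact Lagrangian in $X$ is orientable and has Maslov class zero, and its homology class is an indivisible root.*

For an indivisible dimension vector $d$ and generic stability, the quiver variety is nonempty exactly when $d$ is a root, and it then has dimension $2+d^2$ [CB01, CBV04]. So each of these varieties corresponds to an embedded Lagrangian whose first Betti number is its dimension. The rank one local systems on this Lagrangian form an open torus in the generic multiplicative quiver variety (Lemma 4.3).

The trichotomy of graphs now takes the following form.

**Corollary 1.2.** *Let $\Gamma$ be connected with at least two vertices. The set of genera of closed connected exact Lagrangians in $X$ is $\{0\}$ in type ADE, is $\{0,1\}$ in affine type ADE, and is unbounded otherwise.*

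Indeed, in the last case the fundamental region contains the lattice points of an open cone.

As in [HLT24], we may also frame $X$ by cotangent fibers. Let $F$ consist of $w_i$ distinct fibers over the $i$-th sphere. A *filling* of $F$ is an embedded exact Lagrangian without closed components which agrees with $F$ outside a compact set.

**Theorem 1.3** (Theorem 5.1 and Corollary 5.2). *Suppose that $\Gamma$ has no loops and $w\neq0$. The following are equivalent for $d\in H_2(X)$.*

1. *$F$ has a filling $L$ with $[L]-[F]=d$.*
2. *$\Lambda_w-d$ is a weight of the irreducible module of highest weight $\Lambda_w=\sum w_i\Lambda_i$.*
3. *The Nakajima quiver variety $\mathfrak M(d,w)$ is nonempty.*

To prove existence, we make the core a nodal curve in a holomorphic symplectic surface. A deformation which fixes the real symplectic form makes all curves of class $d$ irreducible. We construct an energy on these curves and show that it has a local minimum. The minimizing curve may be very singular, but it is exact, and its singularities can be smoothed without losing exactness. This part uses no Floer theory.

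**Remark 1.4** (Earlier work). Ritter [Rit10] proved that exact Lagrangians in ADE plumbings are spheres. Abouzaid and Smith [AS12] constrained exact Lagrangians of Maslov class zero in plumbings of real dimension greater than four. For cotangent bundles, the vanishing of the Maslov class is due to Kragh and Abouzaid [Kra13].

In dimension four, Keating [Kea15] constructed exact tori in Milnor fibers. Exact surfaces of higher genus in other Weinstein manifolds appear in [STW16, CG22]. The passage from Lagrangians to representations is developed in [BK16, EL19, KL24, CDG25, Lek26].

**Remark 1.5** (Sources of the methods). Exact spectral curves are known as Boutroux curves [Ber07]. Eynard and Oukassi [EO24] construct plane Boutroux curves by minimizing an energy, and we adapt this idea to a nodal core. The deformation we use is a degenerate twistor deformation [Ver15], and the dimension count is the one familiar from K3 surfaces [BL00]. The smoothing uses Legendrian weaves [CZ22, CGGS24].

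In the converse, generic twisting follows [Rit10], and the use of cohomology modules follows [IU05]. Counting components by characters follows [HLRV13], and the argument with weights of line bundles follows [RS17].

### Notations

The vertex set of $\Gamma$ is $I$. We orient the edges, and write $h(a)$ and $t(a)$ for the head and tail of $a$. Vectors in $\mathbb Z^I$ are ordered coordinatewise, and $q^d=\prod q_i^{d_i}$. A *decomposition* of $d$ is an unordered expression of $d$ as a sum of nonzero vectors in $\mathbb N^I$. A *brick* is a module whose endomorphisms are scalars. Lagrangians are embedded unless stated otherwise.

## 2. Review of plumbings and multiplicative preprojective algebras

### 2.1. Roots

Let $C=\bigcup C_i$ be the core of $X$, with all double points positive. The classes $\alpha_i=[C_i]$ form a basis of $H_2(X)=\mathbb Z^I$. Write $d\cdot d'$ for the intersection form, and put
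$$e(d)=\sum_a d_{h(a)}d_{t(a)},\qquad p(d)=1+\tfrac12d^2=1+e(d)-\sum_i d_i^2 .$$
A closed connected oriented Lagrangian of class $d$ has genus $p(d)$.

We grade $X$ so that both Floer generators at each double point have degree one. This grading comes from a complex volume form. Hence the Maslov class $\mu_L\in H^1(L;\mathbb Z)$ of a Lagrangian reduces to $w_1(L)$.

The Weyl group $W$ is generated by the reflections $d\mapsto d+(d\cdot\alpha_i)\alpha_i$ at vertices without loops. These are induced by Dehn twists. The *fundamental region* $\mathfrak F$ consists of the nonzero $d\ge0$ with connected support and with $d\cdot\alpha_i\ge0$ for all $i$. The *roots* are the elements of $\pm W\mathfrak F$ and the $W$-translates of the $\alpha_i$ without loops.

We use two standard facts about $d\in\mathfrak F$ [Kac80, KR86].

- If $d^2=0$, its support is an affine ADE graph, possibly a single loop. The form on this graph is negative semidefinite with radical $\mathbb Z\delta$, some coordinate of $\delta$ is $1$, and $d\in\mathbb Z\delta$.
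- If $d^2>0$, the general representation of the oriented graph in dimension $d$ is a brick.

**Lemma 2.1** (Kac). *Let $d\in\mathfrak F$ and $0<\beta<d$. Then $\beta\cdot(d-\beta)>0$, unless $d^2=0$ and $\beta\in\mathbb Qd$.*

*Proof.* On the support of $d$ put $x_i=\beta_i/d_i$. Then
$$\beta\cdot(d-\beta)=\sum_i d_ix_i(1-x_i)(d\cdot\alpha_i)+\sum_a d_{h(a)}d_{t(a)}(x_{h(a)}-x_{t(a)})^2 .$$
If this vanishes, $x$ is a constant in $(0,1)$, and $d\cdot\alpha_i=0$ on the support. ∎

### 2.2. Multiplicative preprojective algebras

Let $U(d)$ be the space of representations $(x_a,x_{\bar a})$ of the double quiver, of dimension $d$, with all $1+x_ax_{\bar a}$ invertible. Let $G=\prod GL_{d_i}$ and $G^1=\{g:\prod\det g_i=1\}$. Define $\Phi:U(d)\to G^1$ by the ordered products
$$\Phi_i=\prod_{h(a)=i}(1+x_ax_{\bar a})\prod_{t(a)=i}(1+x_{\bar a}x_a)^{-1}.$$
For a tuple $q$ of nonzero scalars, $Y_q(d)=\Phi^{-1}(q)$ is the space of $d$-dimensional modules over the multiplicative preprojective algebra $\Lambda^q$ [CBS06]. It is empty unless $q^d=1$. Each of its components has dimension at least
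$$\dim U(d)-\dim G^1=e(d)+p(d).\tag{2.1}$$

**Theorem 2.2** ([KS23, Theorem 1.2 and Proposition 4.4]). *Let $\Gamma$ be connected and contain a cycle. Over any field, $\Lambda^q$ is 2-Calabi–Yau and is quasi-isomorphic to its dg version.*

The bimodule resolution used there gives, for finite-dimensional modules,
$$\operatorname{Ext}^{>2}(M,N)=0,\qquad \operatorname{Ext}^2(M,N)=\operatorname{Hom}(N,M)^*,\qquad \chi(M,N)=-\underline{\dim}\,M\cdot\underline{\dim}\,N .\tag{2.2}$$
It also identifies the cokernel of $d\Phi$ in $\operatorname{Lie}G$ with $\operatorname{Ext}^2(M,M)$. So $\Phi:U(d)\to G^1$ is smooth at every brick.

### 2.3. Lagrangians as modules

Keep the hypothesis of Theorem 2.2, and work over a field $K$ of characteristic two. Let $T$ be the union of one cotangent fiber for each vertex. Regard $q$ as a class in $H^2(X;K^\times)$, which twists the wrapped Fukaya category. For a finite rank local system $E$ on a closed exact Lagrangian $L$, put $M(E)=CF(T,(L,E))$.

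**Theorem 2.3.** *The fibers $T$ split-generate the twisted wrapped Fukaya category, and their endomorphism algebra is quasi-isomorphic to $\Lambda^q$. Consequently $E\mapsto M(E)$ is an $A_\infty$-functor inducing isomorphisms*
$$H^*(L;\operatorname{Hom}(E,E'))\cong\operatorname{Ext}^*(M(E),M(E'))$$
*in each of the following settings.*

1. *$q=1$, $L$ is arbitrary, and the $M(E)$ are ungraded $A_\infty$-modules over $\Lambda^1$.*
2. *$\mu_L=0$, $q^{[L]}=1$, and the $M(E)$ are objects of the derived category of $\Lambda^q$. Their cohomology is finite-dimensional, with alternating dimension vector $\pm\operatorname{rk}(E)[L]$.*

This is our only input from Floer theory, and it combines known results. Generation is proved in [CDGG24, GPS24]. It extends to local systems through the criterion of [Ab10, Ab12], and it does not depend on gradings. The endomorphism algebra is the dg version of $\Lambda^q$ by [EL19, KL24], so Theorem 2.2 applies.

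These sources treat the untwisted category. The twist only weights each curve by its homotopy class, and the proofs are unchanged; see [Lek26], where this is spelled out for affine graphs. In the gluing description of [GPS24, KL24], the twist is trivial over a small disc in each $C_i$ and over the complement of these discs. It changes the holonomy along the boundary of the $i$-th disc from $1$ to $q_i$.

## 3. Exact Lagrangians as minimizers of an energy

Throughout this section $d\in\mathfrak F$ is indivisible, and $p=p(d)$.

### 3.1. The holomorphic plumbing

Take a copy of $\mathbb P^1$ for each vertex. For each half-edge choose a coordinate disc $\{|x|<e^4\}$ in the corresponding copy, with disjoint closures. Over this disc the canonical form on $T^*\mathbb P^1$ is $\theta=y\,dx$.

Choose disc bundles in the cotangent bundles, given by $|y|<1$ over the coordinate discs. For each edge, glue the two unit bidiscs by $(x',y')=(y,-x)$. Then
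$$\theta'=-x\,dy=\theta-d(xy).$$
We obtain a complex surface $S$ with a holomorphic symplectic form $\Omega=d\theta$. It contains the core $C$ as a nodal curve. With the form $\omega=\operatorname{Re}\Omega$, a neighborhood of $C$ in $S$ is a neighborhood of the core in $X$. Holomorphic curves are Lagrangian for $\omega$.

On the $i$-th sphere choose a real two-form $\sigma_i$ of integral one, supported away from the closed coordinate discs. Pull it back to $S$ by the bundle projection. For $\tau\in\mathbb C^I$ put
$$\Omega_\tau=\Omega+\sum\tau_i\sigma_i .$$
Locally $\sigma_i=dh\wedge dx$ for a smooth complex function $h$, so $\Omega_\tau=d(y+\tau_ih)\wedge dx$. The coordinates $(x,y+\tau_ih,\tau)$ define a holomorphic family of symplectic surfaces $(S_\tau,\Omega_\tau)$. The cotangent fibers remain holomorphic. If $\tau$ is imaginary, then $\operatorname{Re}\Omega_\tau=\omega$.

**Lemma 3.1.** *The class $\beta$ of a compact curve in $S_\tau$ satisfies $\beta>0$ and $\sum\tau_i\beta_i=0$.*

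*Proof.* The number $\beta_i$ is the intersection number with a fiber outside the coordinate discs, so $\beta_i\ge0$. If $\beta=0$, the curve misses all these fibers. It then lies in the charts at the nodes, which are open in $\mathbb C^2$, and this is impossible. Finally, $\sum\tau_i\beta_i$ is the integral of $\Omega_\tau$ over the curve. ∎

### 3.2. The energy

**Lemma 3.2.** *There are a primitive $\lambda$ of $\omega$ and a real two-form $\kappa$ on $S$, both restricting to zero on $C$, such that:*

1. *$d\kappa=-2\lambda\wedge\operatorname{Im}\Omega_\tau$ for every imaginary $\tau$;*
2. *$\int_D\kappa>0$ for every compact irreducible curve $D\subset S_0$ not contained in $C$.*

*Proof.* At each node, choose one of the two branches. On it write $u=\log x=s+i\varphi$ and $v=xy$. Choose functions $\chi(s),\rho(s)$ with values in $[0,1]$ such that

- $\chi=1$ for $s\le1$, $\chi=0$ for $s\ge3$, and $|\chi'|\le1$;
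- $\rho=0$ for $s\le\frac12$, $\rho=1$ for $s\ge1$, and $\rho'\ge0$.

The form $\Theta=\theta-d(\chi v)$ interpolates between $\theta'$ and $\theta$, and so defines a global smooth primitive of $\Omega$. Write $\Theta=\lambda+i\lambda'$ and put
$$\kappa=\lambda\wedge\lambda'-\tfrac12\operatorname{Im}(d\chi\wedge v\theta)+d(\rho\chi|v|^2d\varphi).$$
The last two terms are supported in $\frac12\le s\le3$.

Since $d(v\theta)=2v\Omega$, we have
$$\Theta\wedge\Omega=-v\,d\chi\wedge\Omega=\tfrac12d(d\chi\wedge v\theta).$$
Also $d(\lambda\wedge\lambda')=\operatorname{Im}(\Theta\wedge\Omega)-2\lambda\wedge\operatorname{Im}\Omega$. This proves (1) for $\tau=0$. On the support of $\sigma_i$ we have $\lambda=\operatorname{Re}(y\,dx)$, so $\lambda\wedge\sigma_i=0$. Hence (1) holds in general.

Away from the interpolation regions, $\kappa=\frac i2\theta\wedge\bar\theta$ is nonnegative on complex lines. Inside them, restrict $\kappa$ to a complex tangent line $dv=v_u\,du$. On this line
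$$\Theta=\big((1-\tfrac12\chi')v-\chi v_u\big)du-\tfrac12\chi'v\,d\bar u .$$
Completing the square, the coefficient of $ds\wedge d\varphi$ in $\kappa$ is
$$\big|(1-\tfrac12\chi'-\rho)v-\chi v_u\big|^2+\big(2\rho-\rho^2+\rho'\chi-\tfrac14\chi'^2\big)|v|^2-\tfrac12\chi'\operatorname{Re}(v^2).$$
This is nonnegative, because $\rho=1$ wherever $\chi'\ne0$. By continuity, $\kappa$ is nonnegative on all complex lines.

A compact irreducible curve $D$ meets the region outside the charts at the nodes. If $\int_D\kappa=0$, then $\theta$ vanishes on an open piece of $D$. So $D$ lies in $C$ or in a fiber, and a fiber contains no compact curve. ∎

Since $\lambda$ vanishes on $C$, it differs from the Liouville form of $X$ by an exact form near $C$. Define the *energy* of a compact effective divisor $D$ by $\mathcal E(D)=\int_D\kappa$. It is continuous in flat families.

**Proposition 3.3.** *Suppose that the support of $d$ has at least two vertices. For some imaginary $\tau$, there is a reduced irreducible curve $D\subset S_\tau$ of class $d$ which is a local minimum of $\mathcal E$ among divisors in $S_\tau$. It can be taken arbitrarily close to $C$.*

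*Proof.* Since $d$ is indivisible, there is $\zeta\in\mathbb R^I$ which vanishes on $d$ and on no $\beta$ with $0<\beta<d$. By Lemma 3.1, every divisor of class $d$ in $S_{t\zeta}$ with $t\neq0$ is reduced and irreducible.

Let $Z=\sum d_iC_i\subset S_0$. It is 1-connected by Lemma 2.1, so $h^0(\mathcal O_Z)=1$ by Ramanujam's lemma [BHPV04, II.12]. Its normal bundle is its dualizing sheaf. Hence $h^0(N_Z)=p$ and $h^1(N_Z)=1$.

Consider the relative Douady space of the family $(S_\tau)$ at $Z$. By the standard obstruction estimate [Kol96, I.2], which is a statement about completed local rings, its dimension is at least $p-1+|I|$. By Lemma 3.1 it maps into the hyperplane $\sum\tau_id_i=0$. So the part $B$ lying over the line $\{t\zeta:t\in\mathbb C\}$ is cut out by $|I|-2$ equations, and has dimension at least $p+1$.

The fiber of $B$ over $t=0$ has dimension at most $h^0(N_Z)=p$. Thus $t$ is nonconstant on a component of $B$ through $Z$. It follows that there are divisors $Z_t\subset S_{t\zeta}$, for all small complex $t$, with $Z_t\to Z$.

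Let $N$ be a small compact neighborhood of $Z$ in $B$. The only divisor of class $d$ supported on $C$ is $Z$. By Lemma 3.2(2), there is $c>0$ with $\mathcal E\ge2c$ on $\partial N\cap\{t=0\}$. For small $t$, we then have $\mathcal E\ge c$ on the fiber of $\partial N$ over $t$, whereas $\mathcal E(Z_t)\to0$. So the minimum of $\mathcal E$ on the fiber of $N$ is attained away from $\partial N$. Take $t$ imaginary and nonzero. ∎

### 3.3. Minimizers are exact

Call a reduced curve *exact* if $\lambda$ has a primitive on its normalization which descends to a continuous function on the curve.

**Proposition 3.4.** *The curve $D$ of Proposition 3.3 is exact.*

*Proof.* We vary $D$ through stable maps, along which the first variation of $\mathcal E$ can be computed. Let $\Sigma_0$ be either the normalization $\tilde D$, or the nodal curve obtained from $\tilde D$ by identifying two points with the same image in $D$. Let $f_0:\Sigma_0\to S_\tau$ be the natural map, and let $g$ be the arithmetic genus of $\Sigma_0$. We claim that
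$$\int_{\Sigma_0}f_0^*\lambda\wedge\eta=0\qquad\text{for all }\eta\in H^0(\omega_{\Sigma_0}).\tag{3.1}$$

This implies the proposition. For $\Sigma_0=\tilde D$, it says that the real closed form $f_0^*\lambda$ is orthogonal to all holomorphic forms, so it equals $dh$. In the nodal case, take $\eta$ with nonzero residues at the two identified points. Stokes' theorem shows that $h$ has the same value at both.

*Step 1: the deformation space.* We may assume $g>0$. The Kuranishi space of the stable map $f_0$, relative to $\mathbb C^I$, has dimension at least
$$\chi(f_0^*TS_\tau)+3g-3+|I|=g-1+|I|.$$
It again maps into a hyperplane. So the Kuranishi space $\mathcal M$ of $f_0$ in the fixed surface $S_\tau$ has dimension at least $g$.

A holomorphic arc in $\mathcal M$ through $f_0$ gives maps $f_z:\Sigma_z\to S_\tau$. The pullback of $\Omega_\tau$ to the total space is $dz\wedge\eta_z$, where $\eta_z\in H^0(\omega_{\Sigma_z})$ is holomorphic in $z$.

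If $\eta_z\equiv0$, the total map has rank one, so every $f_z$ is birational onto $D$. Only finitely many stable maps with irreducible domain have this property, so the arc is constant. A nonconstant arc therefore has an expansion $\eta_z=z^m(\eta+O(z))$ with a *leading form* $\eta\ne0$.

*Step 2: every nonzero $\eta$ is proportional to a leading form.* Choose simple loops $A_1,\dots,A_g$ in $\Sigma_0$ whose periods identify $H^0(\omega_{\Sigma_0})$ with $\mathbb C^g$. We take them away from the singular points of $D$, and in the nodal case one of them encircles the node.

On a Stein tubular neighborhood of $f_0(A_j)$, choose a holomorphic primitive $\theta_j$ of $\Omega_\tau$. The integrals $\int_{A_j}f^*\theta_j$ define a holomorphic map $P:\mathcal M\to\mathbb C^g$. Along an arc, $dP/dz$ is the period vector of $\eta_z$.

By Step 1, $P$ is nonconstant on every nonconstant arc, so it is a finite map of germs. Since $\dim\mathcal M\ge g$, it is surjective. The preimage of any line through $P(f_0)$ thus contains a nonconstant arc. The periods of its leading form point along that line.

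*Step 3: the first variation.* Along a nonconstant arc put $c(z)=\int_{\Sigma_z}f_z^*\lambda\wedge\eta_z$. By Lemma 3.2(1) and Stokes' theorem,
$$d\mathcal E=\pm2\operatorname{Im}(c(z)\,dz)\qquad\text{for }z\ne0 .$$

We have $c(z)=z^m(c_0+o(1))$, where $c_0$ is the integral in (3.1) for the leading form. Only a neighborhood of the node needs comment. There the family is $\xi_1\xi_2=\epsilon(z)$, and the integrand divided by $z^m$ is bounded by a constant multiple of $|d\xi_1|^2/|\xi_1|+|d\xi_2|^2/|\xi_2|$. This is uniformly integrable.

Integrating along rays gives
$$\mathcal E(z)-\mathcal E(0)=\pm\tfrac2{m+1}\operatorname{Im}(c_0z^{m+1})+o(|z|^{m+1}).$$
The images of the $f_z$ are divisors converging to $D$, so the left side is nonnegative for small $z$. Hence $c_0=0$. With Step 2, this proves (3.1). ∎

### 3.4. Exact smoothing

**Lemma 3.5.** *Suppose that any two strands cross in the diagram of a positive braid word on $n$ strands. Then braid relations and contractions $\sigma_j^2\to\sigma_j$ turn the word into any given reduced word for the longest permutation $w_0$.*

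*Proof.* These moves turn a word into any reduced word for its Demazure product. That product is the largest product of a subword in the Bruhat order. So it suffices to find, for each $k$, a subword carrying the lowest $k$ positions to the highest $k$.

View the diagram as a directed graph, oriented from left to right, whose vertices are the crossings and the ends. We need $k$ edge-disjoint paths from the lowest $k$ left ends to the highest $k$ right ends. If they do not exist, Menger's theorem gives a vertex set $V$ containing the former ends and none of the latter, with fewer than $k$ outgoing edges.

Remove the other left ends from $V$ and add the other right ends. This creates no outgoing edge. Now $k$ strands start in $V$ and $n-k$ end in $V$, so $V$ has fewer than $n-k$ incoming edges. Hence some strand stays inside $V$, and some strand stays outside. These two do not cross, a contradiction. ∎

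**Proposition 3.6.** *Let $\tau$ be imaginary, and let $D\subset S_\tau$ be an exact reduced curve. In an arbitrarily small ball around a singular point, $D$ can be replaced by a smooth oriented Lagrangian without closed components, so that the result is still exact.*

*Proof.* Choose holomorphic Darboux coordinates, $\Omega_\tau=dy\wedge dx$, in which no branch is tangent to $x=0$. Then $D$ has $n$ Puiseux sheets $y_j(x)=O(|x|)$. In the real cotangent bundle of the $x$-disc, these are the graphs of the differentials of
$$F_j=\operatorname{Re}\int_0^xy_j\,dx .$$
The $F_j$ give the continuous primitive of $\operatorname{Re}(y\,dx)$ on $D$. Since $\lambda-\operatorname{Re}(y\,dx)$ is exact in the ball, it suffices to find a smooth Legendrian surface in $J^1(\{|x|\le\varepsilon\})$ with three properties:

- it has no Reeb chords, and its Lagrangian projection stays in the ball;
- it is a branched cover of the disc;
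- its front near the boundary is given by the $F_j$.

Write $x=re^{i\varphi}$. A difference $f=F_j-F_k$ has leading term $\operatorname{Re}(cx^\nu)$, with $c\neq0$ and $\nu\ge2$. For small $r$, it therefore changes sign on every half circle. It also satisfies
$$\partial_\varphi f=0\ \Longrightarrow\ f\,\partial_rf>0 .\tag{3.2}$$

The front over $r=\varepsilon/2$ is thus a closed positive braid. After a small perturbation, Lemma 3.5 applies to both of its halves. The front of $n$ generic linear functions over a circle consists of two reduced words for $w_0$. So we can pass from the first front to the second by braid relations and contractions.

Perform these moves as $r$ decreases through an annulus $A$, and fill the inner disc with the linear functions. Braid relations are realized by Legendrian isotopies. A contraction is realized by two adjacent sheets with difference $\operatorname{Re}\xi^{3/2}$, where $\xi=(r-r_0)+i(\varphi-\varphi_0)$. This is the trivalent vertex of [CZ22], and it is a smooth simple branch point of the Legendrian.

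Condition (3.2) holds for the linear functions. It also holds for the two merging sheets in a punctured neighborhood of a branch point. Everywhere else on $A$, the equation $\partial_\varphi f=0$ implies $f\ne0$. By compactness, there is $N$ such that on $A$, for any two distinct sheets,
$$\partial_\varphi f=0\ \Longrightarrow\ Nf^2+f\,\partial_rf>0.\tag{3.3}$$

Multiply the front by a positive nondecreasing function $b(r)$. We take $b$ constant near $0$, equal to $1$ near $\varepsilon$, and with $b'\ge Nb$ on $A$. A Reeb chord over $x\neq0$ would satisfy $\partial_\varphi f=0$ and $b'f+b\,\partial_rf=0$. This contradicts (3.2) or (3.3). There is no chord over $x=0$, since the linear functions are distinct.

Finally, take $b$ and $b'$ sufficiently small on $[0,\varepsilon/2]$, and $b'\le4/\varepsilon$ on $[\varepsilon/2,\varepsilon]$. Since $F_j=O(\varepsilon^2)$, the new Lagrangian has $y=O(\varepsilon)$. ∎

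**Theorem 3.7.** *Every indivisible root is the class of a closed connected oriented exact Lagrangian in $X$.*

*If the root $d$ lies in $\mathfrak F$, the Lagrangian can be taken in any neighborhood of $C$. If moreover $d_i=1$, it can be taken to be a graph over any given compact subset of $C_i$ disjoint from the nodes.*

*Proof.* By Dehn twists and reversal of orientation, it suffices to treat $d\in\mathfrak F$. If $d=\alpha_i$, take $D=C_i$. Otherwise take the curve $D$ of Propositions 3.3 and 3.4.

Apply Proposition 3.6 at every singular point. The class is unchanged, and the result is connected because $D$ is irreducible. Where $D$ has degree one over $C_i$, it is already a smooth graph and is not modified. ∎

## 4. Roots as the classes of exact Lagrangians

Let $L\subset X$ be a closed connected exact Lagrangian. By the Liouville flow we may move $L$ close to the core, and then regard it as lying in the plumbing of any graph containing $\Gamma$ as a full subgraph. So we assume that $\Gamma$ is connected and contains a cycle. Put $k=\overline{\mathbb F}_2$.

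### 4.1. The Maslov class

**Theorem 4.1.** *We have $\mu_L=0$. In particular, $L$ is orientable.*

*Proof.* We use Theorem 2.3(1). Let $\nu:\tilde L\to L$ be the identity if $L$ is orientable, and the orientation cover otherwise. For $\chi$ in the torus $\mathbb T=\operatorname{Hom}(H_1(\tilde L),k^\times)$, put $M_\chi=M(\nu_*\chi)$. Let $H_\chi$ be its cohomology, which is an ordinary $\Lambda^1$-module. There is a ring homomorphism
$$m:H^*(\tilde L;k)\longrightarrow H^*(L;\operatorname{End}\nu_*\chi)=\operatorname{Ext}(M_\chi,M_\chi).$$
It is injective because $\chi$ is a summand of $\nu^*\nu_*\chi$.

Pass to a minimal model of $M_\chi$. Its endomorphism complex is
$$\prod_{s\geq0}\operatorname{Hom}\big((\Lambda^1)^{\otimes s}\otimes H_\chi,H_\chi\big).$$
Let $F^s$ be the set of classes represented by cocycles of length at least $s$. This filtration is multiplicative. The leading part of the differential computes $\operatorname{Ext}^s(H_\chi,H_\chi)$. By (2.2) and completeness, $F^3=0$.

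Choose $\chi$ in the dense open subset of $\mathbb T$ on which the Floer differential has maximal rank. There the $H_\chi$ form a vector bundle whose formation commutes with base change.

A class $a\in H^1(\tilde L;k)=T_\chi\mathbb T$ defines a self-extension of $\chi$, whose Floer module is the cone of $m(a)$. The cohomology of this cone is the first-order deformation of $H_\chi$ in the direction $a$. It has dimension $2\dim H_\chi$, so $m(a)\in F^1$. The length one component of $m(a)$ is the extension class of this deformation. So $m(a)\in F^2$ if the deformation is trivial.

Suppose that $\mu_L\ne0$. Assign integer indices $|z|$ to the points of $T\cap L$ by joining them to a base point of $L$. A rigid polygon from $z$ to $z'$, with wrapped inputs $a_1,\dots,a_s$, then determines a loop $\gamma$ in $L$. The index formula reads
$$|z'|-|z|-\sum|a_j|+s-1=\mu_L(\gamma).$$
Rescaling each generator by $t^{|z|}$ therefore shows that twisting a local system by $t^{\mu_L}$ does not change the cohomology module up to isomorphism.

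Write $\nu^*\mu_L=N\mu'$ with $\mu'$ primitive and $N\neq0$. Every element of $k^\times$ is an $N$-th power, so the modules along the curve $t\mapsto\chi t^{\mu'}$ are all isomorphic. Orbit maps in a module variety are smooth, since the automorphism group of a module is open in its endomorphism space. Hence the first-order deformation in the direction $\mu'$ is trivial, and $m(\mu')\in F^2$.

By Poincaré duality, there is $a\in H^1(\tilde L;k)$ with $a\cup\mu'\ne0$. But $m(a\cup\mu')\in F^1F^2=0$. This contradicts the injectivity of $m$. ∎

### 4.2. Generic twisting

Orient $L$. Let $\mathcal T\subset\mathbb G_m^I$ be the subtorus over $k$ on which all characters in $\mathbb Z^I\cap\mathbb Q[L]$ are trivial. Let $K$ be its function field, and let $q\in\mathcal T(K)$ be its generic point. Theorem 2.3(2) applies. Moreover, every finite-dimensional $\Lambda^q$-module has dimension vector in $\mathbb Q[L]$.

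**Lemma 4.2.** *The class $[L]$ is a root.*

*Proof.* For $E$ of rank one, $M(E)$ is nonzero. A simple subquotient of its cohomology has a dimension vector which is positive, has connected support, and lies in $\mathbb Q[L]$. So $[L]$ is nonzero, has connected support, and has coordinates of one sign. The same holds for every $W$-translate of $[L]$.

Assume $[L]>0$, and apply reflections which lower its height. We reach either $\mathfrak F$, or a multiple $m\alpha_i$ at a vertex without loops. In the second case the genus is $1-m^2$, so $m=1$. ∎

**Lemma 4.3.** *Suppose that $[L]>0$ and that $L$ has positive genus.*

1. *If $E$ is an irreducible local system over $\bar K$, then $M(E)$ is a shift of a brick. If $L$ is a torus, this brick is simple.*
2. *Each connected component of the stack of absolutely irreducible rank $r$ local systems on $L$ is mapped by $M$ isomorphically onto an open substack of $[Y_q(r[L])/G]$, over $K$.*

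*Proof.* Suppose that the lowest and highest cohomology modules of $M=M(E)$ are $H^i$ and $H^j$, with $i<j$. A nonzero map $H^j\to H^i$ would give an endomorphism of $M$ of negative degree. So $\operatorname{Hom}(H^j,H^i)=0$.

Suppose first that $[L]^2>0$. By (2.2), the spectral sequence computing $\operatorname{Ext}^*(M,M)$ from the cohomology modules has three columns, and its middle column survives. Thus $\operatorname{Ext}^1(H^j,H^i)$ contributes endomorphisms of degree $1+i-j\le0$ which act by zero on cohomology. The only endomorphisms of nonpositive degree are the scalars, so this group vanishes. Hence $\chi(H^j,H^i)\ge0$. This contradicts (2.2), since both dimension vectors are positive multiples of $[L]$.

Now suppose that $[L]^2=0$. The Euler form vanishes, so there are no Ext groups between distinct simple modules. Since $M$ is indecomposable, all composition factors of its cohomology are isomorphic. This forces $\operatorname{Hom}(H^j,H^i)\neq0$, again a contradiction. So $M$ lies in one degree, and a brick with isomorphic composition factors is simple. This proves (1).

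In a connected family of irreducible local systems, the Floer cohomology is therefore a vector bundle in a single degree. This defines the morphism of stacks in (2). Both stacks are smooth at the points concerned. By Theorem 2.3, the morphism is injective on geometric points, and bijective on tangent spaces and automorphism groups. So it is an open immersion. ∎

### 4.3. Counting components

The next result is a multiplicative counterpart of [CB01, Theorem 4.4]. It holds for every graph.

**Proposition 4.4.** *Let $q\in(k^\times)^I$. Suppose that $\sum p(\beta_j)\le p(d)$ for every decomposition $d=\sum\beta_j$. Then all components of $Y_q(d)$ have dimension $e(d)+p(d)$. Their number is the number of decompositions with $\sum p(\beta_j)=p(d)$ and all $q^{\beta_j}=1$.*

*Proof.* We count points over large fields $\mathbb F_Q$ containing the $q_i$. The following facts are in [Mac95, Chapter IV] and [Zel81].

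- Irreducible characters $\chi$ of $GL_n(\mathbb F_Q)$ correspond to Frobenius-invariant partition-valued functions $\lambda$ of total size $n$ on $\Xi=\varinjlim\widehat{\mathbb F_{Q^s}^\times}$. We index them so that the one-row partition $(n)$ gives a linear character.
- Regard $\lambda$ as the vector with coordinates $\lambda_l(\xi)$, with the standard inner product $\langle\,,\rangle$. Then $\chi(1)\sim Q^{(n^2-\|\lambda\|^2)/2}$.
- The central character is $\omega_\chi(z)=\prod\xi(z)^{|\lambda(\xi)|}$, with one factor for each Frobenius orbit.
- Harish-Chandra restriction is given by the Littlewood–Richardson rule on each orbit.

*Step 1: one edge.* For characters $\chi,\chi'$ of $GL_n,GL_{n'}$ with labels $\lambda,\lambda'$, put
$$R(\chi,\chi')=\frac1{\chi(1)\chi'(1)}\sum_{x,y}\chi(1+xy)\overline{\chi'(1+yx)},$$
where the sum is over matrices with $1+xy$ invertible. We claim that
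$$0\le R(\chi,\chi')=O\big(Q^{nn'+\langle\lambda,\lambda'\rangle}\big).\tag{4.1}$$
We also claim that $R$ is asymptotic to this power of $Q$ when all the partitions have at most one row.

Fix $x$ of rank $r$; there are asymptotically $Q^{r(n+n'-r)}$ such matrices. In suitable bases,
$$1+xy=\begin{pmatrix}g&*\\0&1\end{pmatrix},\qquad 1+yx=\begin{pmatrix}g&0\\ *&1\end{pmatrix}.$$
Here $g\in GL_r$ and the starred blocks are arbitrary, and each such pair arises from $Q^{(n-r)(n'-r)}$ matrices $y$.

Write the Harish-Chandra restriction of $\chi$ to $GL_r\times GL_{n-r}$ as $\sum_\pi\chi_\pi\otimes\chi_{\lambda/\pi}$. By orthogonality on $GL_r$, the contribution of rank $r$ to $R$ is asymptotic to
$$Q^{nn'+r(n+n')-r^2}\sum_{|\pi|=r}\frac{\chi_{\lambda/\pi}(1)\,\chi_{\lambda'/\pi}(1)}{\chi(1)\chi'(1)} .$$

Only labels $\pi$ contained in both $\lambda$ and $\lambda'$ occur. Every constituent of the skew Schur function $s_{\lambda/\pi}$ dominates the partition obtained by sorting $\lambda-\pi$. Hence
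$$\chi_{\lambda/\pi}(1)=O\big(Q^{((n-r)^2-\|\lambda-\pi\|^2)/2}\big).$$
The term of $\pi$ therefore has exponent at most
$$nn'+\langle\lambda,\lambda'\rangle-\langle\lambda-\pi,\lambda'-\pi\rangle .$$
The last inner product is nonnegative, which gives (4.1). It vanishes only for $\pi=\min(\lambda,\lambda')$. For one-row partitions the skew characters are irreducible, with labels $\lambda-\pi$ and $\lambda'-\pi$. This gives the asymptotic statement.

*Step 2: the whole graph.* The distribution of $(1+xy,1+yx)$ is invariant under independent conjugation of its two entries. So Fourier inversion and Schur's lemma give, also in the presence of loops,
$$\#Y_q(d)(\mathbb F_Q)=\sum_{\chi=(\chi_i)}\frac{\chi(1)^2}{|G|}\,\omega_\chi(q)^{-1}\prod_aR(\chi_{h(a)},\chi_{t(a)}).$$

Let $\lambda^i$ be the label of $\chi_i$. The nonzero vectors $\beta_{\xi,l}=(\lambda^i_l(\xi))_{i\in I}$ form a decomposition of $d$. By (4.1), the term of $\chi$ is $O(Q^{e(d)+\sum(p(\beta)-1)})$.

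The number of $\chi$ with a given decomposition, supported on $s$ elements of $\Xi$, is $O(Q^s)$. Here $s$ is at most the number of parts, with equality exactly when all partitions have at most one row. So only such $\chi$, with $\sum p(\beta)=p(d)$, contribute to the order $Q^{e(d)+p(d)}$.

Fix such a decomposition, in which $\beta$ occurs $n_\beta$ times. Then $\chi$ is a choice of disjoint Frobenius-invariant subsets $\Xi_\beta\subset\Xi$ of sizes $n_\beta$. There are asymptotically $Q^{\sum n_\beta}$ choices, as for squarefree polynomials. The value $\omega_\chi(q)$ is the product of the $\xi(q^\beta)$ over the orbits in the $\Xi_\beta$. It equals $1$ if all $q^\beta=1$. Otherwise its average tends to zero, by orthogonality in one of the $\xi$.

Thus $\#Y_q(d)(\mathbb F_Q)=(c+o(1))Q^{e(d)+p(d)}$, where $c$ is the number in the statement. We conclude by the Lang–Weil estimate and (2.1). ∎

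For affine $D$ and $E$, the next lemma also follows from [Lek26].

**Lemma 4.5.** *Let $\Gamma_0$ be affine with minimal imaginary root $\delta$, and let $m\ge2$. Let $q$ be a parameter over $k$ such that, for $0<\beta\le m\delta$, we have $q^\beta=1$ exactly when $\beta\in\mathbb Z\delta$. Then there is no simple $\Lambda^q$-module of dimension $m\delta$.*

*Proof.* By Proposition 4.4, $Y_q(\delta)$ is irreducible of dimension $e(\delta)+1$. All its modules are simple, and their isomorphism classes form a surface.

Attach a new vertex $\infty$ by one edge to a vertex $0$ with $\delta_0=1$. Put $q_\infty=1$ and $d=m\delta+\alpha_\infty$, so that $p(d)=m$. For $\beta\geq 0$ supported on $\Gamma_0$ we have $p(\beta+\alpha_\infty)\le\beta_0$, and $p(\beta)\le\beta_0$ if $\beta\ne0$. So Proposition 4.4 applies to $d$. The decompositions it counts are
$$d=(r\delta+\alpha_\infty)+\delta+\dots+\delta,\qquad 0\le r\le m.$$
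Hence $Y_q(d)$ has $m+1$ components.

We exhibit all of them, using (2.2) in a larger graph. Let $S_1,\dots,S_m$ be distinct simple modules of dimension $\delta$, and let $S_\infty$ be the simple module at $\infty$. There are no Ext groups between distinct $S_j$. Both $\operatorname{Ext}^1(S_\infty,S_j)$ and $\operatorname{Ext}^1(S_j,S_\infty)$ are one-dimensional. Form extensions
$$0\to\bigoplus_{j\le r}S_j\to N\to S_\infty\to0,\qquad 0\to N\to N_r\to\bigoplus_{j>r}S_j\to0,$$
which are nonsplit on each summand.

The module $N_r$ is indecomposable with distinct composition factors, so it is a brick. As the $S_j$ vary, these modules fill a subset of dimension $2m+\dim G-1=e(d)+p(d)$. Different values of $r$ give disjoint subsets, since $N$ is the submodule generated at $\infty$. So these subsets are dense in the $m+1$ components.

Each $N_r$ has a submodule or a quotient of dimension $\delta$. This is a closed condition, so it holds throughout $Y_q(d)$. It would fail for $S\oplus S_\infty$ if $S$ were simple of dimension $m\delta$. ∎

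### 4.4. Indivisibility

**Theorem 4.6.** *The class $[L]$ is an indivisible root.*

*Proof.* By Lemma 4.2 and Dehn twists, we may assume $[L]=md_0\in\mathfrak F$, with $d_0$ indivisible and $m\geq1$.

Suppose that $d_0^2=0$. Lemma 4.3 gives a simple module of dimension $md_0$ over the generic point of $\mathcal T$. Such a module then exists over a general $k$-point of $\mathcal T$. Lemma 4.5 gives $m=1$.

Suppose that $d_0^2>0$, and put $d=2[L]$. For $0<\beta<d$, the number $\beta\cdot(d-\beta)$ is even, and it is positive by Lemma 2.1. So every decomposition with $s\ge2$ parts satisfies
$$p(d)-\sum p(\beta_j)=1-s+\tfrac12\sum\beta_j\cdot(d-\beta_j)\ge1 .$$
By Proposition 4.4, $Y_{q'}(d)$ is irreducible for every $q'\in\mathcal T(k)$.

Let $\mathcal Y\subset\Phi^{-1}(\mathcal T)$ be the open set of bricks. It is smooth over $\mathcal T$, and its nonempty fibers over $k$-points are irreducible. So $\mathcal Y$ is smooth and irreducible.

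Since $L$ has genus at least two, it carries irreducible local systems of rank two. The determinant of the fiber at a base point is a line bundle on their stack, on which scalars act with weight two. By Lemma 4.3(2), it spreads out to a $G$-equivariant line bundle of weight two on a nonempty invariant open subset of $\mathcal Y$. Take a coherent equivariant extension and its double dual. This gives an equivariant line bundle of weight two on all of $\mathcal Y$.

Let $V\subset Y_1(d)$ be the vector space on which all $x_{\bar a}$ vanish. Its general point is a brick, by Section 2.1. Restrict the line bundle to $V\cap\mathcal Y$, and extend it to $V$ in the same way. Its fiber at the origin is a character $\prod\det_i^{n_i}$ of $G$. Therefore
$$2=\sum n_id_i\in2m\mathbb Z,$$
and $m=1$. ∎

This completes the proof of Theorem 1.1.

## 5. Nakajima quiver varieties and framed Lagrangians

Let $\Gamma$ again be arbitrary, and let $0\ne w\in\mathbb N^I$. Let $F$ consist of $w_i$ cotangent fibers over $C_i$, away from the nodes, oriented to meet $C$ positively.

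Following [CB01], add a vertex $\infty$ joined to each $i$ by $w_i$ edges. We also put one loop at $\infty$, so that the Weyl group is unchanged. Call the new graph $\Gamma^w$, its fundamental region $\mathfrak F^w$, and its plumbing $X^w$. A neighborhood $N$ of $C$ in $X$ is also an open subset of $X^w$, and in it $C_\infty$ coincides with $F$.

**Theorem 5.1.** *Every filling $L$ of $F$ has an orientation agreeing with that of $F$ at infinity. A class $d\in H_2(X)$ equals $[L]-[F]$ for some filling if and only if $d+\alpha_\infty\in W\mathfrak F^w$.*

*Proof.* Let $L$ be a filling. Apply the negative Liouville flow until $L$ differs from $F$ only in a small part of $N$. A primitive of the Liouville form on $L$ is constant on each end, and the flow makes these constants arbitrarily small.

Choose a small function $h$ on $C_\infty$ which equals these constants near $N$ and vanishes near the double point of $C_\infty$. Join $L\cap N$ to the graph of $dh$, and smooth that double point by Proposition 3.6. The result is a closed connected exact Lagrangian in $X^w$.

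By Theorem 1.1 it is orientable. Orient it to agree with $C_\infty$; this gives the required orientation of $L$. Its class $[L]-[F]+\alpha_\infty$ is a root with positive coefficient at a vertex with a loop. So it lies in $W\mathfrak F^w$.

For the converse, Dehn twists are compactly supported and act on $d+\alpha_\infty$ by the reflections. So we may assume $d+\alpha_\infty\in\mathfrak F^w$. This vector is indivisible. Choose an annulus in each disc of $F\cap N$.

Theorem 3.7 gives a closed connected exact Lagrangian of this class which, over each annulus, is the graph of a small exact form. Cut off the primitives, so that the Lagrangian agrees with $F$ near the outer boundaries of the annuli. Now replace the part beyond these boundaries by the ends of $F$. Every component has an end, because the closed Lagrangian was connected. ∎

**Corollary 5.2.** *If $\Gamma$ has no loops, the three conditions of Theorem 1.3 are equivalent.*

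*Proof.* The condition $d+\alpha_\infty\in\mathfrak F^w$ says that $d\ge0$, that $\Lambda_w-d$ is dominant, and that each component of the support of $d$ meets the support of $w$. By [Kac90, Proposition 11.2], the $W$-translates of these $\Lambda_w-d$ are exactly the weights. So (1) is equivalent to (2). The equivalence of (2) and (3) is Nakajima's theorem [Nak94, Nak98]. ∎

**Example 5.3** (The ADHM quiver). Let $\Gamma$ be a single loop and $w=1$. Then $C\cup F$ is the framed immersed sphere of [HLT24], and the quiver variety for $d=n[C]$ is $\operatorname{Hilb}^n(\mathbb C^2)$.

By Theorem 5.1, $F$ has a filling of class $n[C]$ exactly when $n\ge0$, and this filling has genus $n$. By Theorem 1.1, the closed connected exact Lagrangians in the same manifold are all tori of class $\pm[C]$.
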